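\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bd}{\overline{\delta}}
\newcommand{\bu}{\overline{u}}
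\newcommand{\bL}{\overline{L}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ni}{Ni}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}

\title[Galois orbits of $p$-adic analytic covers]{Galois orbits of $p$-adic analytic covers of the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the action of the absolute Galois group of a number field on towers of covers of the projective line with a fixed branch locus, whose monodromy lies in a uniform pro-$p$ group with semisimple Lie algebra. For every branch locus with at least three points, we prove that the Galois orbit of almost every tower is open in its rational Nielsen class. This is a converse to the branch cycle lemma and a non-abelian analogue of Serre's open image theorem. It gives the exact growth of the fields of moduli along the tower, and it shows that every algebraic fiber of the tower has open Galois group. The proof realizes the graded Galois Lie algebra by polynomial vector fields and computes their generic rank.
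\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime number and $K$ a number field. Write $G_K=\Gal(\overline K/K)$, and let $\chi\colon G_K\to\Z_p^\times$ be the cyclotomic character. Let $S\subset\PP^1(K)$ be a set of $m\geq3$ points, put $X=\PP^1_K\setminus S$, and choose $s\in X(K)$. The maximal pro-$p$ quotient $\Pi$ of $\pi_1(X_{\overline K},s)$ is generated by loops $\gamma_i$ around the points $i\in S$, with the single relation that their product, in a suitable order, is trivial.

The group $G_K$ acts on $\Pi$, and hence on the set $\Hom(\Pi,\Gamma)$ of continuous homomorphisms to any pro-$p$ group $\Gamma$. The \emph{rational Nielsen class} $\Ni(\rho)$ of $\rho\in\Hom(\Pi,\Gamma)$ is the set of all $\rho'$ for which there is $\nu\in\Z_p^\times$ such that $\rho'(\gamma_i)$ is conjugate to $\rho(\gamma_i)^\nu$ for every $i\in S$. The branch cycle lemma \cite{Fried} says that $\sigma(\gamma_i)$ is conjugate to $\gamma_i^{\chi(\sigma)}$. Thus
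\[
G_K\cdot\rho\subset\Ni(\rho).
\]

\begin{prob}\label{prob}
How much of $\Ni(\rho)$ does the Galois orbit occupy? In particular, what is the degree of the field of moduli of the cover defined by $\rho$?
\end{prob}

For $S=\{0,1,\infty\}$, this is a quantitative form of Grothendieck's problem of describing the Galois orbits of dessins d'enfants \cite{Esquisse}. We answer it, up to a constant factor, along almost every tower of covers with monodromy in a semisimple uniform pro-$p$ group.

\subsection{The branch cycle lemma and its converse}

Problem \ref{prob} makes sense for covers with any monodromy group. It has an immediate answer for rigid classes. Beyond that case it has been approached from several directions.
\begin{itemize}
\item If the branch points move, then the braid group supplies large orbits; see Fried--V\"olklein \cite{FV}. For families of compact curves, Katzarkov--Pantev--Simpson \cite{KPS} found Zariski dense monodromy orbits on character varieties. Hilbert irreducibility transfers results on finite covers to most fibers of a family, but not to a prescribed fiber. It gives nothing when $m=3$.
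\item The behavior of prescribed fibers is central to the program of Fried to extend Serre's open image theorem \cite{Serre72} to towers of Hurwitz spaces \cite[Appendix D]{BF}. The same issue arises in the work of Roberts--Venkatesh \cite{RV}.
\item For $m=3$, Gonz\'alez-Diez and Jaikin-Zapirain \cite{GJ} proved that the action on regular dessins is faithful. The graded Lie algebra of the outer Galois action on $\Pi$ was determined by Hain--Matsumoto \cite{HM} and Brown \cite{Brown}, following Ihara \cite{Ihara} and Deligne \cite{Deligne}. These results concern the acting group and do not compute its orbits.
\item Litt \cite{Litt} proved that a non-trivial semisimple $p$-adic representation that is sufficiently close to the trivial one has an infinite Galois orbit.
\end{itemize}

Let $\fg\neq0$ be a semisimple Lie algebra over $\Q_p$, of dimension $d$ and absolute rank $r$. Let $\Lambda\subset\fg$ be a $\Z_p$-lattice with $[\Lambda,\Lambda]\subset2p\Lambda$. From now on, $\Gamma$ is the set $\Lambda$ with the Campbell--Hausdorff group law. These are exactly the non-trivial uniform pro-$p$ groups with semisimple Lie algebra, and every semisimple $p$-adic Lie group of positive dimension contains one as an open subgroup \cite{DDMS}. We put
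\[
\Gamma_k=\Gamma/p^k\Lambda,\qquad R=\Hom(\Pi,\Gamma)\simeq\Lambda^{m-1},\qquad e=(m-1)d-mr.
\]
We give $R$ its Haar measure, which is the limit of the uniform measures on the finite sets $\Hom(\Pi,\Gamma_k)$.

\begin{thm}\label{thm:main}
There is a non-zero convergent power series $\Delta$ on $R$ with the following property. If $\Delta(\rho)\neq0$, then $G_K\cdot\rho$ is a compact analytic submanifold of $R$ of dimension $e+1$, and it is open in $\Ni(\rho)$. In particular, this holds for almost every $\rho$.
\end{thm}

There is no hypothesis on $p$, on $K$, or on the position of $S$ and $s$.

Let $\rho_k\colon\Pi\to\Gamma_k$ be the reduction of $\rho$. It defines a Galois cover of $X_{\overline K}$ with group $\rho_k(\Pi)$. The \emph{field of moduli} $M_k$ of this cover is the fixed field of the group of all $\sigma\in G_K$ such that $\sigma\rho_k$ is conjugate to $\rho_k$ under $\rho_k(\Pi)$.

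\begin{thm}\label{thm:finite}
For almost every $\rho\in R$, there are constants $c_1,c_2>0$ such that
\begin{enumerate}
\item $|G_K\cdot\rho_k|\geq c_1|\Ni(\rho_k)|$ for all $k\geq 1$;
\item $[M_k:K]=c_2\,p^{k((m-2)d-mr+1)}$ for all sufficiently large $k$.
\end{enumerate}
\end{thm}

For example, let $p$ be odd, $\Gamma=\ker(\SL_n(\Z_p)\to\SL_n(\mathbb F_p))$ and $S=\{0,1,\infty\}$. Two random elements of $\Gamma$ then define a tower of regular dessins whose fields of moduli eventually have degree $c_2p^{k(n^2-3n+3)}$. The branch cycle lemma accounts only for a cyclotomic subfield, whose degree is of order $p^k$.

For almost every $\rho$, the group $\rho(\Pi)$ is open in $\Gamma$ and has trivial center. Then $\rho$ extends uniquely to a homomorphism $\pi_1(X_{M_\infty},s)\to\rho(\Pi)$, where $M_\infty=\bigcup_kM_k$. This homomorphism can be specialized at points of $X$.

\begin{thm}\label{thm:fibers}
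For almost every $\rho\in R$ and for every $t\in X(\overline K)$, the specialization
$\Gal(\overline K/M_\infty(t))\to\Gamma$ has open image.
\end{thm}

For a representation defined over a number field, Cadoret--Tamagawa \cite{CT} prove openness outside finitely many points of each degree. In Theorem \ref{thm:fibers} the ground field has infinite degree, and no point is exceptional.

\subsection{General remarks on the proofs}

The Galois action on $\Pi$ gives a graded Lie algebra $\fu$ of derivations of a free Lie algebra. Its elements define polynomial vector fields on $\fg^{m-1}$. These are the leading terms of analytic vector fields tangent to the Galois orbits. The main task is to show that they have generic rank $e$; see Theorem \ref{thm:rank}. Only a few coefficients of the elements of $\fu$ are known explicitly, so we use degenerations in which only those coefficients survive.

For three branch points, we let one residue tend to zero. The Soul\'e elements then become the Hamiltonian vector fields of quadratic functions indexed by the positive roots, and their brackets give the missing directions. For more branch points, we let all but three residues tend to zero, so that the other branch points behave like base points. Kummer theory and the first Soul\'e element show that $\fu$ moves the fibers over these points independently. This step needs a good choice of the three points, which is provided by an empty circle.

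For $m=3$, the inertia group at $p$ already contains enough Soul\'e elements. We obtain the following local statement.

\begin{thm}\label{thm:local}
Let $p$ be odd, $K=\Q$ and $S=\{0,1,\infty\}$. Fix a place of $\overline\Q$ above $p$. For almost every $\rho\in R$, there is $c_3>0$ such that the ramification index of this place in $M_k/\Q$ is at least $c_3[M_k:\Q]$ for all $k$.
\end{thm}

\begin{rem}
We do not determine the exceptional sets. We also do not treat monodromy groups that are not pro-$p$, or local monodromy of prescribed finite order. In particular, we make no claim about the modular towers of \cite{BF}.
\end{rem}

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects facts on $R$ and on free Lie algebras, and selects the three branch points. Section \ref{sec:lie} introduces $\fu$ and contains all of the arithmetic input. The rank computation occupies Section \ref{sec:rank}. The four theorems are proved in Section \ref{sec:orbits}.

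\section{Preliminaries}\label{sec:prelim}

We write $\Omega=\overline\Q_p$, and we denote Killing forms by $\langle\ ,\ \rangle$.

\subsection{The choice of three branch points}

\begin{lem}\label{lem:circle}
After a change of coordinate on $\PP^1_K$, we have $\{0,1,\infty\}\subset S$, and the set
\[
T=(S\cup\{s\})\setminus\{0,1,\infty\}
\]
has the following property. For distinct $t,t'\in T$, at least one of $t/t'$ and $(1-t)/(1-t')$ is not a root of unity.
\end{lem}

\begin{proof}
Embed $K$ in $\C$. We first find three points of $S$ such that $S\cup\{s\}$ lies in one of the two closed discs of the Riemann sphere bounded by the circle through them. Move $s$ to infinity. If $S$ is collinear, any three points will do. Otherwise we take a Delaunay triangle, as follows.

Let $z_1,z_2\in S$ be at minimal distance. Among the points of $S$ off the line $z_1z_2$, choose $z_3$ so that the angle $\omega=\angle z_1z_3z_2$ is maximal. We have $\omega\leq\pi/3$, because $\omega$ is opposite to a shortest side. A point strictly inside the circumcircle either lies between $z_1$ and $z_2$, or sees the segment $z_1z_2$ under an angle larger than $\min(\omega,\pi-\omega)=\omega$. So it does not belong to $S$.

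Now move the three points to $0,1,\infty$. Then $T$ lies in the closed upper or the closed lower half-plane. If both quotients were roots of unity, we would have $|t|=|t'|$ and $|1-t|=|1-t'|$. This forces $t'=\overline t\neq t$, which is impossible.
\end{proof}

We use this coordinate in the rest of the paper, and we put $X_0=\PP^1_K\setminus\{0,1,\infty\}$.

\subsection{The representation space}\label{subsec:space}

The map $\rho\mapsto(\rho(\gamma_i))_{i\neq\infty}$ identifies $R$ with $\Lambda^{m-1}\simeq\Z_p^n$, where $n=(m-1)d$. Let $\cA$ be the $p$-adic completion of the polynomial ring over $\Z_p$ in these $n$ coordinates. The zero set of a non-zero element of $\cA$ has measure zero. Let $Y_i\in\Lambda\otimes\cA$ be the $i$-th projection $R\to\Lambda$.

The Campbell--Hausdorff series makes $\Lambda\otimes\cA$ a group, by the usual estimates for its denominators \cite[Chapters 6 and 9]{DDMS}. The subgroups $p^k\Lambda\otimes\cA$ form a central series whose successive quotients are killed by $p$. So a finitely generated subgroup has a finite $p$-group as its image modulo $p^k$. Hence $\gamma_i\mapsto Y_i$ for $i\neq\infty$ defines a continuous homomorphism
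\[
\rho^{\mathrm{univ}}\colon\Pi\to\Lambda\otimes\cA,
\]
whose value at a point $\rho\in R$ is $\rho$.

The group $E=\Pi\rtimes G_K$ acts on $\Pi$ by conjugation, and we regard $\chi$ as a character of $E$. By the existence of $\rho^{\mathrm{univ}}$, each $\tau\in E$ defines an automorphism $\tau^*$ of $\cA$ with $(\tau^*f)(\rho)=f(\rho\circ\tau)$. Since $\rho^{\mathrm{univ}}$ has finite image modulo $p^2$, the elements with $\tau^*\equiv\mathrm{id}\pmod{p^2}$ form an open subgroup $E_1\subset E$. The next lemma is the standard interpolation of iterates; compare \cite{Poonen}.

\begin{lem}\label{lem:flow}
For $\tau\in E_1$, the series $\partial_\tau=\log\tau^*$ converges to a derivation of $\cA$. Its flow is an analytic map $\Z_p\times R\to R$. This flow preserves every orbit of every closed subgroup of $E$ containing $\tau$.
\end{lem}

\begin{proof}
The operator $\partial_\tau$ is divisible by $p^2$. So $\exp(z\partial_\tau)$ is analytic in $z\in\Z_p$, and it equals $(\tau^z)^*$ for $z\in\Z_{\geq0}$. By continuity it is a ring homomorphism for all $z$. Differentiating at $z=0$ shows that $\partial_\tau$ is a derivation. The last assertion follows from the density of $\Z_{\geq 0}$ in $\Z_p$ and the compactness of the orbits.
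\end{proof}

We will count points with the following result.

\begin{thm}[{Serre \cite[\S3, Th\'eor\`eme 9]{Serre81}}]\label{thm:serre}
Let $W\subset\Z_p^n$ be a non-empty compact analytic submanifold of pure dimension $w$. There is $c>0$ such that the image of $W$ in $(\Z/p^k)^n$ has $cp^{kw}$ elements for all sufficiently large $k$.
\end{thm}

\subsection{The free Lie algebra on two generators}

Let $\bL$ be the free Lie algebra over $\Q_p$ on $x,y$, graded by degree. Put $\bL'=[\bL,\bL]$ and $\bL''=[\bL',\bL']$. The quotient $\bL'/\bL''$ is a free module of rank one over $\Q_p[a,b]$ with basis $[x,y]$, where $a=\ad x$ and $b=\ad y$. For $u\in\bL'$, we define $F_u\in\Q_p[a,b]$ by
\[
u\equiv F_u\cdot[x,y]\pmod{\bL''}.
\]
Elements of $\bL$ can be evaluated at pairs of elements of any Lie algebra. The polynomial $F_u$ describes this evaluation near a commuting pair.

\begin{lem}\label{lem:cartan}
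Let $\fs$ be a simple Lie algebra over $\Omega$, with Cartan subalgebra $\fh$ and root system $\Phi$.
\begin{enumerate}
\item Let $h,h'\in\fh$, and let $\eta=\sum_{\alpha\in\Phi}\eta_\alpha$ be a sum of root vectors. For $u\in\bL'$, we have
\[
u(h,h'+\varepsilon\eta)=\varepsilon\sum_{\alpha\in\Phi}F_u(\alpha(h),\alpha(h'))\,\alpha(h)\,\eta_\alpha+O(\varepsilon^2).
\]
\item Let $u,w\in\bL_k$ and $u',w'\in\bL_{k'}$, where $k,k'\geq2$ have the same parity. If $\langle u,u'\rangle=\langle w,w'\rangle$ as functions on $\fs^2$, then $F_uF_{u'}=F_wF_{w'}$.
\end{enumerate}
\end{lem}

\begin{proof}
The formula in (1) holds for $u=[x,y]$. Modulo $\varepsilon$, the operators $\ad x$ and $\ad y$ act on $\eta_\alpha$ by $\alpha(h)$ and $\alpha(h')$. Elements of $\bL'$ are $O(\varepsilon)$, so elements of $\bL''$ are $O(\varepsilon^2)$. This proves (1).

For (2), take $\eta=\eta_\alpha+\eta_{-\alpha}$ with $\langle\eta_\alpha,\eta_{-\alpha}\rangle=1$. The pair $(a,b)=(\alpha(h),\alpha(h'))$ is arbitrary. By (1), the coefficient of $\varepsilon^2$ in $\langle u,u'\rangle$ is
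\[
-a^2\bigl(F_u(a,b)F_{u'}(-a,-b)+F_u(-a,-b)F_{u'}(a,b)\bigr)=-2(-1)^ka^2F_uF_{u'}.
\]
The same formula holds for $w,w'$.
\end{proof}

We also recall the lemmas of Goursat and Ribet \cite{Ribet}, in their Lie algebra form.

\begin{lem}\label{lem:goursat}
Let $\mathfrak a$ be a subalgebra of a finite product $\prod_j\fs_j$ of simple Lie algebras that maps onto each factor.
\begin{enumerate}
\item The image of $\mathfrak a$ in a product of two factors is either the whole product or the graph of an isomorphism.
\item If $\mathfrak a$ maps onto every product of two factors, then $\mathfrak a=\prod_j\fs_j$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the intersection of the image with either factor is an ideal of that factor. For (2), fix $j$. For each $i\neq j$, the ideal $\ker(\mathfrak a\to\fs_i)$ maps onto $\fs_j$. Since $\fs_j$ is perfect, so does an iterated bracket of all these ideals. This bracket is contained in $\fs_j$.
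\end{proof}

\section{Galois Lie algebras of punctured lines}\label{sec:lie}

\subsection{The graded Galois Lie algebra}

Let $\fp$ be the Lie algebra of the $\Q_p$-pro-unipotent completion of $\Pi$, and let $\fp^k$ be its lower central series. Then $L=\gr\fp$ is the free Lie algebra on the classes $x_i$ of $\log\gamma_i$ for $i\neq\infty$, and $x_\infty=-\sum_{i\neq\infty}x_i$. Let $\Der^k(\fp)$ be the space of continuous derivations with image in $\fp^{k+1}$. The $k$-th graded piece of this filtration is the space of derivations of $L$ of degree $k$.

Choose a $K$-rational tangential base point \cite[\S15]{Deligne} at each $i\in S$, taking $\overrightarrow{01}$ at $0$ and $\overrightarrow{10}$ at $1$. Join it to $s$ by the path that defines $\gamma_i$. For every $i\in S\cup\{s\}$, we obtain an action
\[
\phi^i\colon G_K\to\Aut(\Pi).
\]
These actions agree modulo inner automorphisms, and $\phi^s$ is the action used so far. For $i\in S$ we have $\phi^i(\sigma)(\gamma_i)=\gamma_i^{\chi(\sigma)}$. Every $\phi^i(\sigma)$ acts on $L_k$ by $\chi(\sigma)^k$.

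\begin{defn}
Let $\cG\subset G_K$ be a closed subgroup with $\chi(\cG)$ infinite. Let $\mathfrak U$ be the $\Q_p$-span of the tuples
\[
\bigl(\log\phi^i(\sigma)\bigr)_i\in\prod_{i\in S\cup\{s\}}\Der^1(\fp),\qquad\sigma\in\cG\cap\ker\chi.
\]
We put $\fu(\cG)=\gr\mathfrak U=\bigoplus_{k\geq1}\fu_k(\cG)$ and $\fu=\fu(G_K)$. An element of $\fu(\cG)$ is a tuple $\delta=(\delta^i)_i$ of derivations of $L$.
\end{defn}

In characteristic zero, the logarithms of the elements of a subgroup of a unipotent group span a Lie algebra. Applying this modulo each step of the filtration, we see that $\fu(\cG)$ is a graded Lie algebra. For $\delta\in\fu_k(\cG)$, we have
\begin{equation}\label{eq:special}
\delta^i(x_i)=0\quad(i\in S),\qquad\delta^i-\delta^j=\ad u^{i,j}\quad\text{for a unique }u^{i,j}\in L_k.
\end{equation}
Indeed, the corresponding relations hold in $\mathfrak U$. Moreover, $\ad u\in\Der^k(\fp)$ implies $u\in\fp^k$, because $L$ has trivial center.

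The inclusion $X\subset X_0$ induces a surjection $L\to\bL$. It sends $x_0$ to $x$, sends $x_1$ to $y$, and kills $x_t$ for $t\in S\cap T$. We write $\bd^i$ and $\bu^{i,j}$ for the induced derivations and elements of $\bL$. For $t\in T$, the action induced by $\phi^t$ on the fundamental group of $X_{0,\overline K}$ is the one attached to the ordinary base point $t\in X_0(K)$.

\begin{rem}\label{rem:strict}
We will use the strictness of the weight filtration, as in \cite{HM}. The group $\cG$ acts on $\mathfrak U$ by conjugation, and on $\fu_k(\cG)$ by $\chi^k$. Choose $\sigma\in\cG$ with $\chi(\sigma)$ of infinite order. Modulo any step of the filtration, the eigenspaces of $\sigma$ split the filtration, compatibly with equivariant maps. Thus passing to $\gr$ commutes with taking images under such maps. In particular, for $t\in T$, the Lie algebra $\{\bd^t\mid\delta\in\fu\}$ depends only on the pointed curve $(X_0,t)$ over $K$.
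\end{rem}

\subsection{Kummer and Soul\'e characters}

For $t\in T\cup\{1\}$, $k\geq2$ and $\delta\in\fu_k(\cG)$, define $\ell_k^t(\delta)\in\Q_p$ by
\[
\bu^{t,0}=\ell^t_k(\delta)\,(\ad x)^{k-1}(y)+(\text{terms of degree at least two in }y).
\]
The next theorem lists the known arithmetic results that we need.

\begin{thm}\label{thm:input}
\leavevmode
\begin{enumerate}
\item There is a homomorphism $c\mapsto\kappa_c$, from the subgroup of $K^\times$ generated by all $t$ and $1-t$ with $t\in T$ to the dual of $\fu_1$, such that
\[
\bd^t=\ad\bigl(\kappa_t(\delta)x+\kappa_{1-t}(\delta)y\bigr)\qquad(\delta\in\fu_1,\ t\in T).
\]
We have $\kappa_c=0$ if and only if $c$ is a root of unity.
\item The linear form $\ell_k^1$ on $\fu_k$ is non-zero for every odd $k\geq3$.
\item If $t\in T$ is a root of unity other than $-1$, then $\ell^t_2\neq0$ on $\fu_2$. If $t=-1$ belongs to $T$, then $\ell_3^t=-\frac34\ell_3^1$.
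\item Let $p$ be odd and $K=\Q$, and let $I_p\subset G_\Q$ be an inertia group at $p$. Then $\ell^1_k\neq0$ on $\fu_k(I_p)$ for all sufficiently large odd $k$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), use the map $z\mapsto(z,1-z)$ from $X_0$ to $\mathbb G_m^2$. It identifies the abelianized torsor of paths from $\overrightarrow{01}$ to $t$ with the Kummer torsor of $(t,1-t)$. The corresponding torsor for $\overrightarrow{10}$ is trivial, so $\bd^0=0$ in degree one. Thus $\kappa_c$ is given, up to a common sign, by the Kummer character of $c$ on $\ker\chi$. For $k\geq1$, restriction to $\ker\chi$ is injective on $H^1(K,\Q_p(k))$. Hence this character vanishes only for roots of unity.

Now let $t$ be a root of unity, where $t=1$ stands for $\overrightarrow{10}$. Modulo terms of degree two in $y$, the torsor of paths from $\overrightarrow{01}$ to $t$ is given by polylogarithm classes
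\[
\mathrm{Li}_k(t)\in H^1(K,\Q_p(k)).
\]
By Remark \ref{rem:strict}, a linear combination of the forms $\ell_k^t$ vanishes on $\fu_k(\cG)$ if and only if the same combination of these classes vanishes on $\cG\cap\ker\chi$.

Up to non-zero normalizing factors, these are Soul\'e's cyclotomic classes, and they satisfy the distribution relation $\mathrm{Li}_k(1)+\mathrm{Li}_k(-1)=2^{1-k}\mathrm{Li}_k(1)$; see \cite[\S16]{Deligne} and \cite{Wojtkowiak}. They are the images of Beilinson's cyclotomic elements of $K_{2k-1}(K)\otimes\Q$ under the injective $p$-adic regulator. The element for $t=1$ and odd $k\geq 3$ is non-zero, and so is the element for $t\neq\pm1$ and $k=2$; their archimedean regulators are non-zero multiples of $\zeta(k)$ and $\operatorname{Im}\sum_{j\geq 1}t^j/j^2$. See \cite{Soule,HW}, and \cite[Theorem 2.1]{Goncharov} for the formulation in terms of Galois Lie algebras. This gives (2) and (3).

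For (4), we use the Coleman--Ihara formula (\cite[Theorem C]{Ihara}; see also \cite[\S1]{NSW}). On the norm-coherent units of the local cyclotomic tower, it expresses $\mathrm{Li}_k(1)$ as a non-zero constant times $L_p(k,\omega^{1-k})$ times the $k$-th Coates--Wiles homomorphism. Here $\omega$ is the Teichm\"uller character. The Coates--Wiles homomorphism is non-zero, and each of the finitely many Kubota--Leopoldt functions $L_p(\,\cdot\,,\omega^{2j})$ has finitely many zeros in $\Z_p$.
\end{proof}

\subsection{Inner derivations}

The following computation is the graded form of Ihara's description of the Galois action on the metabelian fundamental group \cite{Ihara}.

\begin{lem}\label{lem:metabelian}
Let $\delta\in\fu_k$ with $k\geq2$, and let $t\in T$. For $i\in\{0,1,\infty\}$, put $U_i=F_{\bu^{t,i}}$.
\begin{enumerate}
\item We have $F_{\bd^t(x)}=-aU_0$ and $F_{\bd^t(y)}=-bU_1$.
\item The derivation $\bd^t$ acts on $\bL'/\bL''$ as multiplication by $ab(U_0-U_1)$.
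\item If $k=2$, then $\bd^t=\ell_2^t(\delta)\ad[x,y]$. If $k=3$, then $U_0-U_1=\ell^1_3(\delta)(a+b)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:special}, we have $\bd^t(x)=[\bu^{t,0},x]$ and $\bd^t(y)=[\bu^{t,1},y]$. This gives (1). Both elements lie in $\bL'$, so $\bd^t$ acts $\Q_p[a,b]$-linearly on $\bL'/\bL''$. Applying the Leibniz rule to $[x,y]$ gives (2).

We also have $\bd^t(x+y)=[\bu^{t,\infty},x+y]$. Hence $aU_0+bU_1=(a+b)U_\infty$, and $a+b$ divides $U_0-U_1$. The $U_i$ are homogeneous of degree $k-2$, and
\[
U_0(a,0)=\ell_k^t(\delta)a^{k-2},\qquad(U_0-U_1)(a,0)=\ell^1_k(\delta)a^{k-2},
\]
because $\bu^{t,0}-\bu^{t,1}=\bu^{1,0}$. This proves (3).
\end{proof}

Fix $\theta\in\fu_3$ with $\ell_3^1(\theta)=1$. For every $t\in T$, the derivation $\overline\theta{}^t$ acts on $\bL'/\bL''$ by the same polynomial
\[
Q=ab(a+b).
\]
Let $\fj\subset\fu$ be the set of all $\delta$ such that $\bd^t$ is inner for one, and hence for every, $t\in T$. It is a graded ideal containing $\fu_1$ and $\fu_2$. For $\delta\in\fj$, write $\bd^t=\ad v_t(\delta)$. Then $v_t\colon\fj\to\bL$ is a homomorphism of graded Lie algebras, and
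\begin{equation}\label{eq:theta}
v_t([\theta,\delta])=\overline\theta{}^t(v_t(\delta)).
\end{equation}

\begin{prop}\label{prop:inner}
For every $t\in T$, there is a homogeneous element $\delta\in\fj$ of degree at least two such that $F_{v_t(\delta)}\neq0$.
\end{prop}

\begin{proof}
Let $U_0,U_1$ be the polynomials attached to $\theta$ and $t$, so that $U_0-U_1=a+b$.

Suppose first that none of $t$, $1-t$ and $t/(t-1)$ is a root of unity. By Theorem \ref{thm:input} (1), there is $\delta_1\in\fu_1$ such that $v_t(\delta_1)=\lambda x+\mu y$ with $\lambda\mu(\lambda-\mu)\neq0$. For $\delta=[\theta,\delta_1]$, we get
\[
-F_{v_t(\delta)}=\lambda aU_0+\mu bU_1=(\lambda a+\mu b)U_1+\lambda a(a+b).
\]
This is non-zero, since $\lambda a+\mu b$ does not divide $a(a+b)$.

In the remaining case, an automorphism of $X_0$ moves $t$ to a root of unity. By Remark \ref{rem:strict}, the assertion depends only on the pointed curve $(X_0,t)$. So we may assume that $X=X_0$ and that $s=t$ is a root of unity.

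If $t\neq-1$, take $\delta\in\fu_2$ with $\ell_2^t(\delta)\neq0$ and apply Lemma \ref{lem:metabelian} (3). If $t=-1$, then $\kappa_t=0$ and $\kappa_{1-t}\neq0$. So there is $\delta_1\in\fu_1$ with $v_t(\delta_1)=y$. For $\delta=[\theta,\delta_1]$, we have $F_{v_t(\delta)}=-bU_1$, and
\[
U_1(a,0)=(\ell_3^t(\theta)-1)\,a=-\tfrac74a\neq0.\qedhere
\]
\end{proof}

\section{Vector fields attached to the Galois Lie algebra}\label{sec:rank}

In this section we extend scalars to $\Omega$, and we write $\fg$ for $\fg\otimes\Omega$. A derivation $D$ of $L$ defines a polynomial vector field on $\fg^{m-1}$. Its $i$-th component, for $i\in S\setminus\{\infty\}$, is obtained by evaluating $D(x_i)$. The \emph{generic rank} of a set of derivations is the largest dimension of the span of their vector fields at a point. This dimension is attained on a dense Zariski open set. We use the letters $x,y,x_i$ also for variable elements of $\fg$.

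\subsection{Three branch points}

The interpretation of the derivations $\bd^0$ as Hamiltonian vector fields goes back to Drinfeld \cite{Drinfeld}. The functions $C_\alpha$ in the next proof are the classical limits of the coefficients of the Casimir connection \cite{MT}.

\begin{prop}\label{prop:three}
Suppose that $\ell_k^1\neq0$ on $\fu_k(\cG)$ for all sufficiently large odd $k$. Then, at a general point $(x,y)\in\fg^2$, the vectors
\[
(0,\bd^0(y))\quad(\delta\in\fu(\cG)),\qquad([w,x],[w,y])\quad(w\in\fg)
\]
span a space of dimension at least $2d-3r$.
\end{prop}

\begin{proof}
It suffices to find one such point. Choose a Cartan subalgebra $\fh$, a set $\Phi^+$ of $N=(d-r)/2$ positive roots, and root vectors with $\langle e_\alpha,e_{-\alpha}\rangle=1$. Fix $x\in\fh$ such that the numbers $\alpha(x)^2$ for $\alpha\in\Phi^+$ are distinct and non-zero.

Let $\mathfrak d$ be the $\Omega$-span of the vector fields $y\mapsto\bd^0(y)$ on $\fg$. It is a Lie algebra, because every $\bd^0$ kills $x$. The projection of our span to the first factor is $[\fg,x]$, of dimension $d-r$. So it is enough to show that $\mathfrak d$ and the fields $y\mapsto[h,y]$ for $h\in\fh$ span a space of dimension at least $d-2r$ at some $y$.

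For a polynomial $f$ on $\fg$, let $\nabla f$ be its gradient with respect to the Killing form. Put
\[
H_f(y)=[\nabla f(y),y],\qquad\{f,g\}(y)=\langle y,[\nabla f(y),\nabla g(y)]\rangle.
\]
Then $[H_f,H_g]=\pm H_{\{f,g\}}$. Write $y=y_\fh+\sum_\alpha y_\alpha e_\alpha$, and let $C_\alpha=y_\alpha y_{-\alpha}$. Its gradient is $y_\alpha e_\alpha+y_{-\alpha}e_{-\alpha}$.

For odd $k$ and $\delta\in\fu_k(\cG)$, we have
\[
\bd^0(y)=-[\bu^{1,0},y]=-\ell^1_k(\delta)\sum_{\alpha\in\Phi^+}\alpha(x)^{k-1}H_{C_\alpha}(y)+O(y^3).
\]
Apply this to $N$ consecutive large odd integers $k$, and invert a Vandermonde matrix. For every $\alpha\in\Phi^+$, we obtain an element of $\mathfrak d$ of the form $H_{C_\alpha}+O(y^3)$. For each non-simple $\gamma\in\Phi^+$, choose a decomposition $\gamma=\alpha+\beta$ into positive roots, and put $D_\gamma=\{C_\alpha,C_\beta\}$. Taking a bracket, we find an element of $\mathfrak d$ of the form $H_{D_\gamma}+O(y^4)$.

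We claim that the $r$ coordinates of $y_\fh$, the $N$ functions $C_\alpha$ and the $N-r$ functions $D_\gamma$ have independent differentials at a general point. We have
\[
D_\gamma=c\,y_\alpha y_\beta y_{-\gamma}+c'\,y_{-\alpha}y_{-\beta}y_\gamma+D'_\gamma,\qquad cc'\neq0.
\]
Here $D'_\gamma$ is zero unless $\alpha-\beta$ is a root, and it involves only $y_{\pm\alpha}$, $y_{\pm\beta}$ and $y_{\pm(\alpha-\beta)}$. These roots have smaller height than $\gamma$ in absolute value.

Differentiate with respect to $y_\fh$, to $y_\alpha$ for simple $\alpha$, and to $y_{\pm\gamma}$ for non-simple $\gamma$. When ordered by height, the Jacobian matrix is block triangular. The diagonal block for $y_\fh$ is the identity, and the block for a simple root $\alpha$ is $y_{-\alpha}$. The block for a non-simple root $\gamma$ has determinant
\[
\frac{\partial(C_\gamma,D_\gamma)}{\partial(y_\gamma,y_{-\gamma})}=c\,y_\alpha y_\beta y_{-\gamma}-c'\,y_{-\alpha}y_{-\beta}y_\gamma\neq0.
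\]
This proves the claim.

We have found $2N=d-r$ independent gradients. For regular $y$, the map $w\mapsto[w,y]$ has a kernel of dimension $r$. So the corresponding fields $H_f$ span a space of dimension at least $d-2r$ at a general point $y$. The coordinates of $y_\fh$ give the fields $[h,y]$, and the other $H_f$ agree with elements of $\mathfrak d$ up to terms of higher order. Evaluate these elements at $\varepsilon y$, and divide each by the appropriate power of $\varepsilon$. The rank is at least $d-2r$ at $\varepsilon=0$, and hence for general $\varepsilon$.
\end{proof}

\subsection{Independence of the base points}

\begin{prop}\label{prop:frames}
At a general point $(x,y)\in\fg^2$, the map
\[
\fj\otimes\Omega\to\fg^T,\qquad\delta\mapsto\bigl(v_t(\delta)(x,y)\bigr)_{t\in T}
\]
is surjective. In particular, a general pair $(x,y)$ generates $\fg$.
\end{prop}

\begin{proof}
The image is a subalgebra. The simple factors of $\fg^T$ are indexed by the pairs $(t,\fs)$, where $t\in T$ and $\fs$ is a simple ideal of $\fg$. Surjectivity onto a given product of factors is a Zariski open condition on $(x,y)$. By Lemma \ref{lem:goursat}, it suffices to treat each factor and each pair of factors separately.

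Fix $(t,\fs)$. Choose $\delta\in\fj_k$ as in Proposition \ref{prop:inner}, and put $F=F_{v_t(\delta)}\neq0$.

\smallskip
\emph{One factor.} Put $w_j=v_t((\ad\theta)^j\delta)$ for $j\geq0$. By \eqref{eq:theta}, we have $F_{w_j}=Q^jF$. We use the notation of Lemma \ref{lem:cartan}. The functions $Q(\alpha(h),\alpha(h'))$ on $\fh^2$ are distinct for distinct roots $\alpha$, since they restrict to $2\alpha(h)^3$ on the diagonal. Choose $h,h'$ so that their values are distinct, and so that $\alpha(h)F(\alpha(h),\alpha(h'))\neq0$ for all $\alpha$. Take every $\eta_\alpha$ non-zero.

By Lemma \ref{lem:cartan} (1) and a Vandermonde determinant, the values at $\varepsilon=0$ of the vectors $\varepsilon^{-1}w_j(h,h'+\varepsilon\eta)$ span the sum of the root spaces. Together with their brackets, they span $\fs$. The same is then true for general $\varepsilon$.

\smallskip
\emph{Two factors.} Let $(t',\fs')\neq(t,\fs)$, and suppose that the map to $\fs\times\fs'$ is never surjective. At a general point, its image is then the graph of an isomorphism. An isomorphism preserves Killing forms. Hence
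\begin{equation}\label{eq:killing}
\langle v_t(\delta'),v_t(\delta'')\rangle_{\fs}=\langle v_{t'}(\delta'),v_{t'}(\delta'')\rangle_{\fs'}\qquad(\delta',\delta''\in\fj)
\end{equation}
as polynomial functions on $\fg^2$.

If $\fs\neq\fs'$, set the $\fs'$-components of $x$ and $y$ equal to zero, and take $\delta'=\delta''=\delta$. Lemma \ref{lem:cartan} (2) gives $F^2=0$, a contradiction.

If $\fs=\fs'$, then $t\neq t'$. By Lemma \ref{lem:circle} and Theorem \ref{thm:input} (1), there is $\delta_1\in\fu_1$ with $v_t(\delta_1)\neq v_{t'}(\delta_1)$. These two elements of $\bL_1$ act on $\bL'/\bL''$ by distinct linear forms $z,z'$ in $a,b$. Put $F'=F_{v_{t'}(\delta)}$ and $\delta^\sharp=[\delta_1,[\theta,\delta]]\in\fj_{k+4}$. Then
\[
F_{v_t(\delta^\sharp)}=zQF,\qquad F_{v_{t'}(\delta^\sharp)}=z'QF'.
\]
Apply \eqref{eq:killing} and Lemma \ref{lem:cartan} (2) to the pairs $(\delta,\delta)$ and $(\delta,\delta^\sharp)$. We get $F^2=F'^2$ and $zQF^2=z'QF'^2$. Thus $z=z'$, which is again a contradiction.
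\end{proof}

\subsection{Arbitrary branch loci}

\begin{thm}\label{thm:rank}
The derivations $\delta^s$ for $\delta\in\fu$ have generic rank at least $e=(m-1)d-mr$.
\end{thm}

\begin{proof}
Put $S'=S\cap T=T\setminus\{s\}$. For $t\in S'$, we have $\delta^s(x_t)=[u^{s,t},x_t]$ by \eqref{eq:special}. Evaluate the vector field of $\delta^s$ at $(x,y,(\varepsilon x_t)_{t\in S'})$, and divide the components indexed by $S'$ by $\varepsilon$. The result is polynomial in $\varepsilon$. Its value at $\varepsilon=0$ is
\begin{equation}\label{eq:limit}
\Bigl(\bd^s(x),\ \bd^s(y),\ \bigl([\bu^{s,t}(x,y),x_t]\bigr)_{t\in S'}\Bigr).
\end{equation}
It suffices to show that these vectors span a space of dimension at least $e$, when $(x,y)$ is general and every $x_t$ is regular.

For $\delta\in\fj$, we have $\bd^s=\ad v_s(\delta)$ and $\bu^{s,t}=v_s(\delta)-v_t(\delta)$. By Proposition \ref{prop:frames}, the span of the vectors \eqref{eq:limit} contains
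\[
\bigl([w,x],\ [w,y],\ ([w_t,x_t])_{t\in S'}\bigr)
\]
for arbitrary $w,w_t\in\fg$. So the kernel of its projection to the first two components has dimension $(m-3)(d-r)$. Since $\bd^s-\bd^0$ is inner, the image of this projection contains all vectors listed in Proposition \ref{prop:three}. That proposition applies by Theorem \ref{thm:input} (2). The dimension is therefore at least
\[
(m-3)(d-r)+2d-3r=e.\qedhere
\]
\end{proof}

\section{Open Galois orbits}\label{sec:orbits}

\subsection{A criterion for openness}

Let $P_1,\dots,P_r$ be homogeneous generators of the algebra of invariant polynomials on $\fg$, of degrees $d_1,\dots,d_r$. Scale them to have integral coefficients in a basis of $\Lambda$. Define
\[
P\colon R\to\Z_p^{mr},\qquad P(\rho)=\bigl(P_j(\rho(\gamma_i))\bigr)_{i\in S,\ 1\leq j\leq r}.
\]
Its components belong to $\cA$. Let $\nu\in\Z_p^\times$ act on the $(i,j)$-th coordinate by $\nu^{d_j}$. In $\Gamma$, the $\nu$-th power map is multiplication by $\nu$, and conjugation by $w$ is $\exp(\ad w)$. Hence
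\begin{equation}\label{eq:sandwich}
E\cdot\rho\subset\Ni(\rho)\subset P^{-1}(\Z_p^\times\cdot P(\rho)).
\end{equation}

\begin{lem}\label{lem:submersion}
The Jacobian matrix of $P$ has a non-zero minor $\Delta_1\in\cA$ of size $mr$.
\end{lem}

\begin{proof}
The leading terms at the origin of the components of $P$ are the polynomials $P_j(Y_i)$, where we put $Y_\infty=-\sum_{i\neq\infty}Y_i$. It suffices to treat these. At a general point, all $Y_i$ are regular semisimple and they generate $\fg$. The common kernel of the differentials of the $P_j$ at $Y_i$ is $[\fg,Y_i]$. So the kernel of the Jacobian matrix is the kernel of the sum map
\[
\bigoplus_{i\in S}[\fg,Y_i]\to\fg.
\]
This map is surjective, because the orthogonal complement of its image is the common centralizer of the $Y_i$. Its kernel has dimension $m(d-r)-d=n-mr$.
\end{proof}

For a closed subgroup $\cE\subset E$, let $\fv(\cE)$ be the associated graded space of the $\Q_p$-span of the elements $\log\tau\in\Der^1(\fp)$ for $\tau\in\cE\cap\ker\chi$. It consists of derivations of $L$.

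\begin{prop}\label{prop:criterion}
Suppose that $\chi(\cE)$ is infinite and that $\fv(\cE)$ has generic rank at least $e$. Then there is a non-zero $\Delta\in\cA$ such that, whenever $\Delta(\rho)\neq0$, the orbit $\cE\cdot\rho$ is a compact analytic submanifold of dimension $e+1$ and is open in $\Ni(\rho)$.
\end{prop}

\begin{proof}
Let $\fm$ be the maximal ideal of the ring of formal power series over $\Q_p$ in the coordinates of $R$. The Taylor expansion of $\rho^{\mathrm{univ}}$ at the origin extends to a continuous homomorphism of Lie algebras
\[
\ev\colon\fp\to\fg\otimes\fm,\qquad\log\gamma_i\mapsto Y_i\quad(i\neq\infty).
\]
It satisfies $\ev\circ\,\tau=(1\otimes\tau^*)\circ\ev$. Let $\tau\in\cE\cap E_1$ with $\chi(\tau)=1$. Then $\tau^*$ is unipotent modulo each power of $\fm$. Taking logarithms gives
\[
(1\otimes\partial_\tau)(Y_i)=\ev\bigl((\log\tau)(\log\gamma_i)\bigr).
\]
Every element of $\cE$ has a positive power in $E_1$, so these $\tau$ suffice to define $\fv(\cE)$. Consequently, for each homogeneous $D\in\fv(\cE)$ of degree $k$, some linear combination of the $\partial_\tau$ agrees with the vector field of $D$ modulo $\fm^{k+2}$.

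By hypothesis, there are $e$ homogeneous elements of $\fv(\cE)$ whose vector fields have a non-zero minor of size $e$. This minor is the leading term of the same minor of the corresponding linear combinations. By multilinearity, there are $\tau_1,\dots,\tau_e\in\cE\cap E_1\cap\ker\chi$ such that $\partial_{\tau_1},\dots,\partial_{\tau_e}$ have a non-zero minor $\Delta_2\in\cA$ of size $e$.

Choose $\tau_0\in\cE\cap E_1$ with $\chi(\tau_0)$ of infinite order, and put $\Delta_3=\langle Y_0,Y_0\rangle$. We have $\tau^*\Delta_3=\chi(\tau)^2\Delta_3$ for every $\tau\in E$. Therefore
\[
\partial_{\tau_0}\Delta_3=\log(\chi(\tau_0)^2)\,\Delta_3,\qquad\partial_{\tau_j}\Delta_3=0\quad(1\leq j\leq e).
\]
Put $\Delta=\Delta_1\Delta_2\Delta_3$, and suppose that $\Delta(\rho)\neq0$. Then $\partial_{\tau_0},\dots,\partial_{\tau_e}$ are linearly independent at $\rho$.

Since $\Delta_3(\rho)\neq0$, we have $P(\rho)\neq0$. So $\Z_p^\times\cdot P(\rho)$ is a compact submanifold of dimension one. Since $\Delta_1(\rho)\neq0$, its preimage $W$ under $P$ is a manifold of dimension $n-mr+1=e+1$ near $\rho$.

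Applying the flows of $\partial_{\tau_0},\dots,\partial_{\tau_e}$ successively to $\rho$ gives an analytic map $\Z_p^{e+1}\to R$. By Lemma \ref{lem:flow} and \eqref{eq:sandwich}, its image lies in $\cE\cdot\rho\subset W$. Its differential at the origin is injective. By the inverse function theorem, $\cE\cdot\rho$ contains a neighborhood of $\rho$ in $W$.

Finally, $\cE$ acts by analytic automorphisms of $R$ that preserve $W$. So the orbit is open in $W$ and is everywhere a manifold of dimension $e+1$. It is open in $\Ni(\rho)$ by \eqref{eq:sandwich}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The space $\fv(G_K)$ contains $\delta^s$ for every $\delta\in\fu$. So the assertion follows from Theorem \ref{thm:rank} and Proposition \ref{prop:criterion}.
\end{proof}

The same argument applies to $\cE=E$. We also need the orbits of $\Pi\subset E$. For almost every $\rho$, the elements $\rho(\gamma_0)$ and $\rho(\gamma_1)$ generate $\fg$. In that case $\rho(\Pi)$ is open in $\Gamma$. An element $w$ of its centralizer satisfies $\exp(\ad w)=1$, so $w=0$. The orbit $\Pi\cdot\rho$ is the set of conjugates of $\rho$ under $\rho(\Pi)$, and it is thus a compact submanifold of dimension $d$.

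\begin{proof}[Proof of Theorem \ref{thm:finite}]
By the definition of $M_k$, we have
\[
[M_k:K]=|E\cdot\rho_k|\,/\,|\Pi\cdot\rho_k|.
\]
For almost every $\rho$, the orbits $E\cdot\rho$ and $\Pi\cdot\rho$ are compact submanifolds of dimensions $e+1$ and $d$. So (2) follows from Theorem \ref{thm:serre}.

Similarly, $|G_K\cdot\rho_k|$ is bounded below by a positive multiple of $p^{k(e+1)}$. To prove (1), we need an upper bound of the same order for $|\Ni(\rho_k)|$. Let $\lambda$ be the Haar probability measure on $\Z_p^{mr}$, and let $\mu$ be the image under $P$ of the measure on $R$. For $k\geq1$, the sets
\[
A_k(z)=\Z_p^\times\cdot z+p^k\Z_p^{mr}\qquad(z\in\Z_p^{mr})
\]
form a partition of $\Z_p^{mr}$. These partitions become finer as $k$ grows, and $\lambda(A_k(z))\leq p^{k(1-mr)}$.

Let $C>0$, and consider all cells $A$ of these partitions with $\mu(A)>C\lambda(A)$. Their union is the disjoint union of the maximal ones, so it has $\lambda$-measure at most $1/C$. It follows that, for $z$ outside a $\lambda$-null set, there is $C_z$ with
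\[
\mu(A_k(z))\leq C_z\,p^{k(1-mr)}\qquad\text{for all }k.
\]
The preimage of a null set under $P$ is null, since $P$ is a submersion almost everywhere by Lemma \ref{lem:submersion}. Every lift to $R$ of an element of $\Ni(\rho_k)$ lies in $P^{-1}(A_k(P(\rho)))$. Hence, for almost every $\rho$,
\[
|\Ni(\rho_k)|\leq p^{kn}\mu\bigl(A_k(P(\rho))\bigr)\leq C_{P(\rho)}\,p^{k(e+1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibers}]
By compactness, $\sigma\in G_K$ fixes $M_\infty$ if and only if $\rho\circ\sigma=h\rho h^{-1}$ for some $h\in\rho(\Pi)$. For almost every $\rho$, the element $h$ is unique, and $\sigma\mapsto h$ is the specialization at $s$. If $h$ is close to the identity, then $h\rho h^{-1}$ is a point of $\Ni(\rho)$ close to $\rho$. By Theorem \ref{thm:main}, it equals $\rho\circ\sigma$ for some $\sigma\in G_K$. So the specialization at $s$ has open image for almost every $\rho$.

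For any other $t\in X(\overline K)$, apply this over $K(t)$ with base point $t$. A path from $s$ to $t$ identifies the two fundamental groups, compatibly with the outer Galois actions. The resulting bijection of representation spaces preserves the measures. Thus each $t$ excludes only a null set of $\rho$, and $X(\overline K)$ is countable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $I_p$ be the inertia group of the chosen place, and put $\cE=\Pi\rtimes I_p$. We have $\chi(I_p)=\Z_p^\times$ and $L=\bL$. The space $\fv(\cE)$ contains $\ad L$, and it contains $\delta^s$ for all $\delta\in\fu(I_p)$. Hence it also contains every $\delta^0$. A general pair generates $\fg$. So Proposition \ref{prop:three} and Theorem \ref{thm:input} (4) show that $\fv(\cE)$ has generic rank at least $2d-3r=e$.

By Proposition \ref{prop:criterion}, the orbit $\cE\cdot\rho$ is a compact submanifold of dimension $e+1$ for almost every $\rho$. The ramification index in $M_k/\Q$ is
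\[
[I_p:I_p\cap\Gal(\overline\Q/M_k)]=|\cE\cdot\rho_k|\,/\,|\Pi\cdot\rho_k|.
\]
By Theorem \ref{thm:serre}, this is a positive constant times $p^{k(e+1-d)}$ for large $k$. Comparing with Theorem \ref{thm:finite} (2) completes the proof.
\end{proof}

\end{document}
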